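# Weighted Strichartz estimates and the critical power for semilinear waves outside arbitrary obstacles

Claude

*Autonomous unpublished manuscript*

## 1. Main results

We shall determine the critical power for small-amplitude conservative wave equations outside an obstacle on which no geometric condition is imposed. Let $n\ge3$, let $K\subset\{|x|<2\}$ be any compact set, and put $\Omega=\mathbb R^n\setminus K$. The unknown $u$ takes values in $\mathbb R^N$, and the nonlinear term satisfies
$$F=\nabla_uG,\qquad |\nabla_u^jG(x,u)|\le C_0|u|^{p+1-j},\quad j=0,1,2,\tag{1.1}$$
with $G$ measurable in $x$ and $C^2$ in $u$. For real scalar equations the gradient form is automatic, and the main examples are $|u|^p$ and $|u|^{p-1}u$. We consider
$$\square u=F(x,u)\ \text{ in }\mathbb R_+\times\Omega,\qquad u|_{\partial\Omega}=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\tag{1.2}$$
with data in $H^1_0(\Omega)\times L^2(\Omega)$ supported in $|x|\le2$. Functions on $\Omega$ are extended by zero, and $\partial=(\partial_t,\nabla_x)$.

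Let us recall what is known. When $K$ is empty, the critical power for smooth data is the Strauss exponent $p_c$, the positive root of $(n-1)p^2-(n+1)p-2=0$. John [10] proved this for $n=3$. In general the blowup is due to Sideris [20] and the existence to Georgiev, Lindblad and Sogge [8], whose proof applies to all $F$ as in (1.1). Zhou and Han [26] showed that blowup below $p_c$ persists outside any smooth obstacle.

Existence above $p_c$ outside *nontrapping* obstacles was proved by Du, Metcalfe, Sogge and Zhou [6] for $n=4$, and by Hidano, Metcalfe, Smith, Sogge and Zhou [9] for $n=3,4$. Weak trapping was admitted by Yu [24] and, on black hole backgrounds, in [15] and [16]. See also [13] for the defocusing energy-critical equation.

The results on the Strauss exponent all rest on integrated decay of local energy. This fails for general obstacles, where the decay may be only logarithmic ([19], [2]). Keir [12] has suggested that such slow decay may cause nonlinear instability. Conservation of energy is enough for defocusing equations and for small data at the energy-critical power (cf. [3]). For a focusing subcritical power it is not, since $\|\nabla u\|_2$ does not control $\|u\|_{p+1}$ on an unbounded domain. To our knowledge, no global existence theorem was available for such powers outside a general obstacle, and it was not known whether trapping can change the critical power.

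It turns out that it does, in every dimension $n\ge 3$. Set
$$p_*=1+\frac{4(n-1)}{(n+1)(n-2)},\qquad \bar p=1+\frac{4n}{(n+1)(n-2)}.$$

**Theorem 1.1.** *Let $p_*<p<\bar p$. There are $\varepsilon_0>0$ and $C$, depending on $n,N,p,C_0$ but not on $K$, such that if $\varepsilon=\|\nabla u_0\|_2+\|u_1\|_2\le\varepsilon_0$, then (1.2) has a global weak solution with*
$$\sup_{t\ge0}\big(\|\partial u(t)\|_2+\|u(t)\|_{p+1}\big)\le C\varepsilon.\tag{1.3}$$

Suppose that, in addition,
$$|\nabla_u^2G|\le C(1+|u|^{2/(n-2)}).\tag{1.4}$$
Then (1.2) is locally well posed in $H_0^1\times L^2$ by the energy method, and (1.3) holds for the unique solution.

**Theorem 1.2.** *There is a smooth obstacle $K$, diffeomorphic to a ball, with the following property. For each $1<p<p_*$ there are $N$ and $G\in C^\infty(\Omega\times\mathbb R^N)$ satisfying (1.1) and (1.4), and a sequence of smooth compatible data, supported in $|x|\le2$ and tending to zero with all their derivatives, for which the solutions of (1.2) blow up in finite time.*

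One has $p_c<p_*\le p_{\rm conf}<\bar p$, where $p_{\rm conf}=(n+3)/(n-1)$, with equality only for $n=3$. Thus the critical power rises from $1+\sqrt2$ to $3$ when $n=3$, and from $2$ to $11/5$ when $n=4$. Since (1.1) is only an upper bound, the condition $p<\bar p$ restricts the growth of $F$ for large $u$, not its order of vanishing at $0$.

Two questions are left open. One is the case $p=p_*$. The other is the real scalar equation $\square u=|u|^p$ for $p_c<p\le p_*$, since the examples in Theorem 1.2 are systems depending on $x$. For complex-valued solutions of $\square u=|u|^p$ and $n=3$, we prove blowup for all $p<3$ at the end of the paper.

Here is the heuristic behind $p_*$. Put $\nu=(n-1)/2$. A source of unit strength and frequency $\lambda\ll1$ emits a wave of amplitude $\lambda^{\nu-1}|x|^{-\nu}$ and loses energy at the rate $\lambda^{n-1}$. Trapped energy can therefore sustain it until $T=\lambda^{1-n}$. At that time the amplitude at $|x|\approx T$ is $T^{-2/(p_*-1)}$, because
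$$\frac2{p_*-1}=\nu+\frac1{k_*},\qquad \frac1{k_*}=\frac{n-3}{2(n-1)}.\tag{1.5}$$

Our proof of Theorem 1.1 uses the main idea of [8]: one places weights in the inhomogeneous Strichartz estimate, so that the nonlinear term is handled by Hölder's inequality and is never differentiated. The weights in [8] are Lorentz invariant. Our obstacle may radiate at any time, so our weights must instead be invariant under time translations, like those in the $L^2$ estimates of Keel, Smith and Sogge [11].

For dyadic $R\ge2$ let $A_R=\{R\le|x|<2R\}$, and let $A_1=\{|x|<2\}$. With $Q_{R,j}=[jR,(j+1)R)\times A_R$, set
$$[f]_R^{k,q}=R^{-(n+1)/q}\big\|\,\|f\|_{L^q(Q_{R,j})}\big\|_{\ell^k_j(\mathbb Z)},\qquad \|f\|_{\gamma,k,q}=\sup_RR^\gamma[f]^{k,q}_R.$$
Since $\ell^k\subset\ell^{kp}$,
$$\|\,|f|^p\|_{p\gamma,k,q/p}\le\|f\|_{\gamma,k,q}^p.\tag{1.6}$$
We use exponents satisfying
$$1<r\le2,\qquad \frac{n-1}{n+1}\Big(1-\frac1r\Big)\le\frac1q\le1-\frac1r,\qquad \frac1r-\frac1q<\frac2{n+1}.\tag{1.7}$$
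In the next two theorems, $f$ has compact support in $[0,T]\times\mathbb R^n$, and $w$ solves $\square w=f$ in $\mathbb R^{1+n}$ with zero data. The constants are independent of $T$ and of the support.

**Theorem 1.3.** *Assume (1.7), $q\le k\le\infty$, and*
$$\frac{n+1}q<\gamma<\nu\Big(\frac1r+\frac1q\Big)+\frac1k.\tag{1.8}$$
*Then $\|w\|_{\gamma,k,q}\le C\|f\|_{\gamma+2,k,r}$.*

A source that does not decay in time forces $k=\infty$, and this suffices only for $p>p_{\rm conf}$. To go further we use the fact that the radiated energy is bounded.

**Theorem 1.4.** *Let $n\ge4$ and $k=k_*$. Let $r,q,\gamma$ be as in Theorem 1.3, with*
$$(\nu+1/r)(1-2/q)<1,\tag{1.9}$$
*and let $b\ge a>n$, $b>n+1$. Suppose that $f=f_0+f_1+f_2$ and*
$$|f_0|\le\langle x\rangle^{-a},\quad \|f_1\|_{b,\infty,r}\le1,\quad\|f_2\|_{\gamma+2,k,r}\le1,\quad\|\partial w(T)\|_2\le1.$$
*Then $|w|\le C\langle x\rangle^{2-n}+w_1+w_2$, where $\|w_1\|_{a-2,\infty,q}+\|w_2\|_{\gamma,k,q}\le C$.*

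Let us show how these estimates give Theorem 1.1. Throughout, $\zeta\in C_0^\infty((-2,2))$ is even, $0\le\zeta\le1$, and $\zeta=1$ on $[-1,1]$.

**Lemma 1.5.** *Let $p_*<p<\bar p$. Suppose that $u\in C([0,T];H_0^1)\cap C^1([0,T];L^2)$ vanishes for $|x|>t+2$, and that $|\square u|\le C|u|^p$ in $\Omega$. If $\delta=\sup_t\|\partial u(t)\|_2$ is small enough, then $\|u(t)\|_{p+1}\lesssim\delta$. The constants are independent of $T$ and $K$.*

*Proof.* The function $w=(1-\zeta(|x|/2))u$ has zero data. By Sobolev's inequality, $\|\partial w(t)\|_2\lesssim\delta$ and
$$|\square w|\lesssim|u|^p+g,\qquad g=(|u|+|\nabla u|)1_{|x|\le4},\qquad\|g(t)\|_2\lesssim\delta.$$
We first prove that
$$\|1_{[0,T]}u\|_{\gamma,\infty,q}\lesssim\delta\quad\text{for some }q\text{ and }\gamma\text{ with }\ \frac{n+1}q<\frac2{p-1}<\gamma<n-2.\tag{1.10}$$
We shall take $r=q/p$ and $q<2n/(n-2)$. Then $r\le2$, because $p_*\ge n/(n-2)$, and $\|u(t)-w(t)\|_q\lesssim\delta$. The other conditions in (1.7) become
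$$1\le q-p\le\frac{n+1}{n-1},\qquad q>\frac{(n+1)(p-1)}2.$$

*Case 1: $p>p_{\rm conf}$.* Take $q$ slightly larger than $(n+1)(p-1)/2$. The conditions on $q$ hold since $p_{\rm conf}<p<\bar p$. Also $\nu(p+1)/q>2/(p-1)$, so we may choose $\gamma$ between these two numbers. Let $X(T')=\|1_{[0,T']}u\|_{\gamma,\infty,q}$. As $p\gamma>\gamma+2$, Theorem 1.3 and (1.6) give
$$X(T')\le C\delta+CX(T')^p,\qquad 0\le T'\le T.\tag{1.11}$$
Since $X$ is continuous and $X(0)=0$, (1.10) follows.

*Case 2: $p_*<p\le p_{\rm conf}$.* Here $n\ge4$. Take $q=p+1$, or $q$ slightly larger if $p=p_{\rm conf}$. Then (1.7) and (1.9) hold. By (1.5) there is a $\gamma>2/(p-1)$ satisfying (1.8) with $k=k_*$. Put $a=p(n-2)$ and $b=p(a-2)$. Then
$$a-n>\frac{2(n-3)}{n+1},\qquad b-n=(p+1)(a-n)>1.$$
Let $X(T')$ be the infimum of those $X$ for which, on $[0,T']$,
$$|u|\le X\langle x\rangle^{2-n}+v_1+v_2,\qquad \|v_1\|_{a-2,\infty,q}\le X,\quad\|v_2\|_{\gamma,k_*,q}\le X.$$
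This is a norm of $1_{[0,T']}u$, and it is continuous in $T'$.

By (1.6), the $p$-th powers of the three terms have the sizes required of $f_0,f_1,f_2$ in Theorem 1.4, multiplied by $X^p$. We include $g$ in $f_1$ and $|u-w|$ in $v_1$. Theorem 1.4 then yields (1.11). Since $\gamma<\nu+1/k_*\le n-2$, we again obtain (1.10).

We pass to a fixed time $t$ as in the proof of the improved Sobolev inequalities (cf. [14]). Let $h\ge1$. If $h\le T$, choose an interval $I\subset[0,T]$ of length $h$ containing $t$, and let $u^h(x)$ be the mean of $u$ over $I\times B(x,h)$. If $h>T$, let $u^h=0$. In both cases
$$\|u(t)-u^h\|_2\lesssim h\delta,\qquad|u^h|\le C_1\delta h^{-\gamma}.$$
The first bound is Poincaré's inequality. The second follows from (1.10). If $|x|\le2h$, sum over $R\lesssim h$ and use $\gamma<n$. If $|x|>2h$, Hölder's inequality gives the bound $C\delta(|x|/h)^{(n+1)/q}|x|^{-\gamma}$.

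Hence the integral of $|u(t)|^2$ over $\{|u(t)|\ge2C_1\delta h^{-\gamma}\}$ is $O(\delta^2h^2)$. Summing over dyadic $h$,
$$\int_{|u|\le2C_1\delta}|u(t)|^{p+1}dx\lesssim\delta^{p+1}\sum_hh^{2-\gamma(p-1)}\lesssim\delta^{p+1}.$$
On the remaining set we use $\|u(t)\|_{2n/(n-2)}\lesssim\delta$. ∎

To prove Theorem 1.1, replace $G$ by $\zeta(|u|/L)G$. This preserves (1.1) uniformly in $L$ and makes $F$ globally Lipschitz. The resulting solution $u_L$ is global, conserves energy, and vanishes for $|x|>t+2$. As long as $\delta=\sup_{[0,T]}\|\partial u_L\|_2$ is small, the lemma and conservation of energy give
$$\delta^2\le C\varepsilon^2+C\delta^{p+1}.$$
By continuity, (1.3) holds for $u_L$. By Rellich's theorem a subsequence converges in $L^{p+1}_{\rm loc}$, and its limit is the required solution. Under (1.4) the same argument applies to the local solution itself.

Theorem 1.3 is proved in §2, Theorem 1.4 in §3, and Theorem 1.2 in §4.

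## 2. Translation invariance and the weighted Strichartz estimate

We may assume that $f$ is real and scalar. Choose finitely many $\theta\in S^{n-1}$ and $\varphi_\theta\in C_0^\infty$ with
$$\sum_\theta\sum_{\lambda\in2^{\mathbb Z}}\varphi_\theta(\xi/\lambda)=1,\qquad \xi\ne0,$$
where $\varphi_\theta$ is supported in $1/2\le|\xi|\le2$ and within an angle $\pi/8$ of $-\theta$. Suppressing $\theta$, put
$$S_\lambda(t,z)=(2\pi)^{-n}\int e^{iz\cdot\xi+it|\xi|}\varphi_\theta(\xi/\lambda)\frac{d\xi}{|\xi|},\qquad S_\lambda^\pm f=(1_{\pm t>0}S_\lambda)*f.$$
Then $w=\operatorname{Im}\sum_{\theta,\lambda}S^+_\lambda f$. Stationary phase and integration by parts give, for every $L$,
$$|S_\lambda(t,z)|\lesssim\lambda^{n-1}(1+\lambda|z|)^{-\nu}\big(1+\lambda\big||t|-|z|\big|\big)^{-L},\tag{2.1}$$
$$|S_\lambda(t,z)|\lesssim\lambda^{n-1}(1+\lambda|t|+\lambda|z|)^{-L}\quad\text{if }(\operatorname{sgn}t)\,z\cdot\theta\le|z|/2.\tag{2.2}$$

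Let $\mathcal Sf=\sum_{\pm,\theta,\lambda}|S^\pm_\lambda f|$. Theorem 1.3 follows from the next result by summing over $R_0$, since (1.8) makes both geometric series converge.

**Proposition 2.1.** *Assume (1.7) and $q\le k\le\infty$. If $f$ is supported in $\mathbb R\times A_{R_0}$, then*
$$[\mathcal Sf]_R^{k,q}\lesssim R_0^2\,[f]^{k,r}_{R_0}\times\begin{cases}(R_0/R)^{(n+1)/q},&R\le8R_0,\\ (R_0/R)^{\nu(1/r+1/q)+1/k}\log(R/R_0),&R\ge16R_0.\end{cases}$$

*Proof.* Rescale so that $R_0=1$. Then $f$ is supported in $|y|\le2$, and $R$ may now be less than $1$. If $R\le8$, put $D=1$ and $U=\{|x|\le16\}$. Otherwise put $D=R$ and $U=A_R$.

Fix the sign and $\theta$. Let $f_j=1_{[j,j+1)}(t)f$ and
$$\Sigma_i=\{(t,x):x\in U,\ i\le t\mp|x|<i+1\},$$
so that $|\Sigma_i|\approx D^n$. We claim that
$$D^{-n/q}\|S_\lambda^\pm f_j\|_{L^q(\Sigma_i)}\le\kappa_\lambda(i-j)\|f_j\|_r,\qquad\sum_{\lambda,i}\kappa_\lambda(i)\lesssim D^{-\nu(1/r+1/q)}\log2D.\tag{2.3}$$
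Note that if $(t,x)\in\Sigma_i$, $(s,y)\in\operatorname{supp}f_j$ and $\pm(t-s)>0$, then
$$\big||t-s|-|x-y|\big|\ge|i-j|-3.$$

For $\lambda\le1$, (2.1) lets us take $\kappa_\lambda(i)=C\lambda^{n-1}(1+\lambda D)^{-\nu}(1+\lambda|i|)^{-2}$. These terms sum to $O(D^{-\nu}\log2D)$, since $n-2\ge\nu$. For $\lambda>1$ and $|i|\ge4$, (2.1) lets us take $\kappa_\lambda(i)=CD^{-\nu}(\lambda|i|)^{-2}$.

There remains the case $\lambda>1$, $|i-j|\le3$. Let $q_0=2(n+1)/(n-1)$. By (1.7), the point $(1/r,1/q)$ lies in the triangle with vertices $(\frac12,\frac12)$, $(\frac12,\frac1{q_0})$ and $(1,0)$, and
$$\sigma=1-\frac{n+1}2\Big(\frac1r-\frac1q\Big)>0.$$
At the three vertices we use, respectively, Plancherel's theorem, the estimate
$$\|e^{it\sqrt{-\Delta}}h\|_{L^{q_0}(\mathbb R^{1+n})}\lesssim\|h\|_{\dot H^{1/2}}$$
of Strichartz [21] together with Minkowski's inequality, and (2.1).

If $D\ge16$, the set $\Sigma_i$ extends over a time $O(D)$, and $|x-y|\approx D$. The three operator norms are therefore at most constant multiples of
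$$\lambda^{-1}D^{1/2},\qquad\lambda^{-1/2},\qquad\lambda^\nu D^{-\nu}.$$
The Riesz–Thorin theorem gives $\kappa_\lambda=C\lambda^{-\sigma}D^{-\nu(1/r+1/q)}$.

If $D=1$, only $|t-s|\le20$ occurs. Split the kernel into dyadic pieces $|t|\approx d$, with $1/\lambda\le d\lesssim1$, the first piece being $|t|\le1/\lambda$. After localizing to time intervals of length $d$, the three norms of such a piece are at most constant multiples of
$$d/\lambda,\qquad(d/\lambda)^{1/2},\qquad(d/\lambda)^{-\nu}.$$
Interpolation gives $(d/\lambda)^\sigma$, which sums in $d$ to $O(\lambda^{-\sigma})$. This proves (2.3).

Let $b_i=D^{-n/q}\|\sum_\lambda|S_\lambda^\pm f|\|_{L^q(\Sigma_i)}$. By (2.3) and Young's inequality,
$$\|b\|_{\ell^k}\lesssim D^{-\nu(1/r+1/q)}(\log2D)\,\big\|\|f_j\|_r\big\|_{\ell^k}.$$
If $R\ge16$, each $Q_{R,j}$ meets $O(R)$ of the $\Sigma_i$, and each $\Sigma_i$ meets $O(1)$ of the $Q_{R,j}$. Since $q\le k$, Hölder's inequality bounds the norm we want by $CR^{-1/k}\|b\|_{\ell^k}$. If $R\le8$, we use $\ell^q\subset\ell^k$ within each unit time interval and get $CR^{-(n+1)/q}\|b\|_{\ell^k}$. ∎

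## 3. Bounds for sources that do not decay in time

We now prove Theorem 1.4. The outgoing part of the wave can be recovered from the data at time $T$, and so it inherits an $L^2$ bound from the energy. This use of incoming and outgoing parts goes back to Enss [7].

Fix $R$ and let $x\in A_R$. Put $f'=(f_0+f_1)1_{|y|<R/4}$ if $R\ge16$, and $f'=0$ otherwise. Proposition 2.1, with $k=\infty$ in the first inequality, gives
$$[\mathcal S(f_0+f_1-f')]_R^{\infty,q}\lesssim R^{2-a},\qquad[\mathcal Sf_2]_R^{k,q}\lesssim R^{-\gamma}.\tag{3.1}$$
Here we used $a-2>n-2>(n+1)/q$. Thus $\mathcal S(f-f')$ can be put into $w_1+w_2$. It remains to treat $S_\lambda^+f'$ for $R\ge16$.

We first observe that, for every $t'$,
$$\iint_{|t'-s\mp|x-y||\le1/\lambda}|f'(s,y)|\,dy\,ds\lesssim\lambda^{-1}(1+\lambda)^{1/r}.\tag{3.2}$$
For $f_0$ this holds because $a>n$. For $f_1$, consider the part $y\in A_{R_0}$ of the region of integration. If $\lambda R_0\le1$, it meets $O(1/(\lambda R_0))$ of the sets $Q_{R_0,j}$. Otherwise it meets $O(1)$ of them and has measure $O(R_0^n/\lambda)$. By Hölder's inequality its contribution is $O(\lambda^{-1}R_0^{n-b}(1+\lambda R_0)^{1/r})$. This is summable in $R_0$ because $b>n+1$.

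Since $|x-y|\approx R$, (2.1) and (3.2) give
$$|S^+_\lambda f'|\lesssim\lambda^{n-2}(1+\lambda)^{1/r}(1+\lambda R)^{-\nu}.\tag{3.3}$$
The frequencies $\lambda\le1/R$ therefore contribute $O(R^{2-n})$.

Let $\lambda>1/R$. If $\pm x\cdot\theta\le0$, then (2.2) applies to $S_\lambda^\pm f'$, because $|y|\le|x-y|/3$. With (3.2) it yields
$$|S_\lambda^\pm f'|\lesssim\lambda^{n-2}(\lambda R)^{-n}\qquad\text{if }\pm x\cdot\theta\le0.$$
Where $x\cdot\theta>0$ we write
$$S_\lambda^+f'=S_\lambda*f-S_\lambda^-f'-S_\lambda*(f-f').$$
Combining these facts with (3.3), we find that on all of $A_R$
$$|S_\lambda^+f'|\lesssim\lambda^{n-2}(\lambda R)^{-n}+\sum_\pm|S_\lambda^\pm(f-f')|+Z_\lambda,$$
where
$$Z_\lambda=\min\big(|S_\lambda*f|,\ R^{-\nu}\lambda^{\nu-1}(1+\lambda)^{1/r}\big).$$
The first term sums in $\lambda$ to $O(R^{2-n})$, and the second is covered by (3.1).

Now $S_\lambda*f$ is a free half-wave, whose $L^2_x$ norm is $O(\lambda^{-1}\|\partial w(T)\|_2)$. Plancherel's theorem in $t$ and the trace theorem give the standard estimate
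$$\|e^{it\sqrt{-\Delta}}h\|_{L^2(\mathbb R\times A_R)}\lesssim R^{1/2}\|h\|_2$$
(see [11]). Hence $[Z_\lambda]_R^{2,2}\lesssim\lambda^{-1}R^{-n/2}$. Together with the pointwise bound, this shows that for $2\le m<\infty$
$$[Z_\lambda]_R^{m,m}\lesssim R^{-\nu-1/m}\lambda^{-2/m}\big(\lambda^{\nu-1}(1+\lambda)^{1/r}\big)^{1-2/m}.$$
If $q\le m\le k$, the left side dominates $[Z_\lambda]_R^{k,q}$.

For $1/R<\lambda\le1$ take $m=k_*$, which is exactly the value at which the power of $\lambda$ vanishes. For $\lambda>1$ take $m=q$; the power is then negative by (1.9). Consequently
$$\sum_{\lambda>1/R}[Z_\lambda]_R^{k,q}\lesssim R^{-\nu-1/k_*}\log R\lesssim R^{-\gamma},$$
and these terms go into $w_2$. ∎

## 4. Trapped waves and blowup below the critical power

Let $B$ be the unit ball. Our obstacle is a bowl: thicken the cap $\{|x|=1,\ x_n\le1/2\}$ outwards and round off the rim. Then $\Omega$ is connected. It coincides with $B$ near the circle
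$$\mathcal C=\{x_1^2+x_2^2=1,\ x_3=\dots=x_n=0\}.$$

Waves trapped along $\mathcal C$ will serve as a clock, so that a time-independent potential can imitate a prescribed time-dependent source. As in Tao [22], we first choose the solution and then fit the potential to it.

Fix $1<p<p_*$ and put $\beta=2/(p-1)$. Let $M$ be a large integer, to be chosen last. The unknown is $u=(\Psi,y)\in\mathbb C^{M+1}\times\mathbb R$. For large $T$ set
$$J=T^{1/M},\qquad l=\lfloor(\log T)^2\rfloor,\qquad\lambda=T^{-1/(n-1)}.$$
We write $X\lessapprox Y$ if $X\le C(\log T)^CY$, where $C$ may depend on $M$.

### The clock

Let $\omega_0$ be the first positive zero of the Bessel function $J_\kappa$, where $\kappa=l+n/2-1$. Let
$$e_0=c\,(x_1+ix_2)^l|x|^{-\kappa}J_\kappa(\omega_0|x|),\qquad\|e_0\|_{L^2(B)}=1.$$
This is a Dirichlet eigenfunction of $B$. Put $\omega_j=\omega_0+J^{-j}$ for $1\le j\le M$.

**Lemma 4.1.** *There is a function $\chi\in C_0^\infty(B)$ with $0\le\chi\le1$, with $\int\chi\gtrapprox1$, and with each derivative $\lessapprox1$. Its support tends to $\mathcal C$ as $T\to\infty$, and on it $|e_0|\gtrsim1$ and $\operatorname{dist}(x,\partial B)\gtrapprox1$.*

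*Moreover, for $0\le j\le M$ there are numbers $0\le c_j\lessapprox1/J$, with $c_0=0$, and smooth Dirichlet solutions $\psi_j$ of $(\square+c_j\chi)\psi_j=0$ in $\Omega$, whose data are supported in $|x|<2$. For $|t|\le3T$, $\psi_j$ and each of its derivatives is $\lessapprox1$. In a fixed neighborhood of $\mathcal C$ in $\overline\Omega$, for these $t$,*
$$\psi_j=e^{i\omega_jt}e_j(x)+O(T^{-\infty})\ \text{ with all derivatives},\qquad|e_j-e_0|\lessapprox1/J.\tag{4.1}$$

*Proof.* Restrict the Dirichlet Laplacian of $B$ to functions of angular frequency $l$ in the $(x_1,x_2)$ plane. Write $j_{\kappa,1}$ for the first positive zero of $J_\kappa$. The zeros of $J_\kappa$ and $J_{\kappa+1}$ interlace, and $j_{\kappa,1}=\kappa+c\kappa^{1/3}+O(\kappa^{-1/3})$; see [18, §10.21]. So the lowest eigenvalue $\omega_0^2=l^2(1+o(1))$ is simple, and the next one, $j_{\kappa+1,1}^2$, exceeds it by at least $1$.

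On these functions $-\Delta\ge l^2/\varrho^2$, where $\varrho^2=x_1^2+x_2^2$. We apply Agmon's argument [1] with the weight $\exp(c\,l(1-\delta-\varrho)_+)$, for small $c=c(\delta)$, and then elliptic regularity. It follows that $e_0$ and its derivatives are $O(e^{-c'l})=O(T^{-\infty})$ outside any fixed neighborhood of $\mathcal C$.

The function $|e_0|$ attains its maximum, which is $\gtrsim1$, on a circle, and $|\nabla e_0|\lessapprox1$. Let $\chi$ be a rotation invariant bump of width $l^{-C}$ about that circle.

For small $c\ge0$, the lowest eigenvalue of $-\Delta+c\chi$ is $\omega_0^2+c\int\chi|e_0|^2+O(c^2)$, and the eigenfunction is $e_0+O(c)$ in $L^2$. Choose $c_j$ so that this eigenvalue equals $\omega_j^2$, and call the eigenfunction $e_j$. The bound for $e_j-e_0$ follows by elliptic regularity. Agmon's argument applies to $e_j$ as well.

Let $\chi_0$ be a fixed cutoff to a small neighborhood of $\mathcal C$. Then $e^{i\omega_jt}\chi_0e_j$ solves the equation in $\Omega$ up to $O(T^{-\infty})$. It is therefore within $O(T^{-\infty})$, in $L^2$, of the exact solution with the same data. Define $\psi_j$ by convolving this exact solution in time with $e^{i\omega_jt}\varphi(t)$, where $\varphi\in C_0^\infty((-\frac12,\frac12))$ has integral $1$. The convolution preserves the main term, and each time derivative now costs only $O(l)$. Elliptic regularity gives the remaining bounds. ∎

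Put $\Gamma=J^{-1/3}(\psi_0,\dots,\psi_M)$. For $|t|\le3T$, let $j\ge1$ be the least index with $|t|J^{-j}\le\pi$. Then $j\le M$, and
$$|e^{i\omega_jt}-1|+|e^{i\omega_0t}-1|\ge|e^{itJ^{-j}}-1|\gtrsim J^{-1}\min(1,|t|).$$
By (4.1), for $x\in\operatorname{supp}\chi$ and $t,t'\in[-T/2,5T/2]$,
$$|\Gamma(t,x)-\Gamma(t',x)|\ge J^{-2}\min(1,|t-t'|).$$
Also, the first four time derivatives of $\Gamma$ are bounded by $1$.

Suppose that $\Psi$ is within $J^{-7}$ of $\Gamma(t_0,x)$, where $t_0\in[-2,2T+2]$. Every minimizer of $|\Gamma(\cdot,x)-\Psi|^2$ on $[-T/2,5T/2]$ then lies within $2J^{-5}$ of $t_0$. There the second derivative of this function is at least $J^{-4}$. Hence the minimizer $\tau(x,\Psi)$ is unique and smooth, and
$$\tau(x,\Gamma(t,x))=t.$$

Let $\Xi(x,\Psi)$ be the product of $\zeta(J^{16}|\Psi-\Gamma(\tau,x)|^2)$ and a cutoff in $\tau$ which equals $1$ near $[0,2T]$ and is supported in $[-1,2T+1]$. Extend it by zero. By the implicit function theorem, the $\Psi$-derivatives of orders one and two of $\tau$ and $\Xi$ are $O(J^{A})$, where $A$ is an absolute constant.

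### The source

Let
$$\mu=J^{-2A-1},\qquad m(t)=\cos(\lambda t^2/T),\qquad f=\mu\,m(t)\chi(x).$$
Let $y^0$ be the Dirichlet solution of $\square y^0=f$ with zero data, and put $W(t,x)=\int_0^tf\,\partial_ty^0\,dt'$.

**Lemma 4.2.** *For $|t|\le3T$,*
$$\|W\|_\infty\lessapprox\mu^2,\qquad\|\partial y^0\|_2+\sum_{d\le2}\|\partial_t^dy^0\|_\infty\lessapprox\mu.$$

*Proof.* Let $P=\sqrt{-\Delta_\Omega}$ and $m_t(\sigma)=\int_0^te^{-i\sigma t'}m(t')\,dt'$. Then
$$\partial_ty^0+iPy^0=\mu e^{itP}m_t(P)\chi,\qquad W=\tfrac12\mu^2\chi\,|m_t|^2(P)\chi.$$
Van der Corput's lemma gives $|m_t|^2\lesssim T/\lambda=\lambda^{-n}$ everywhere, and $|m_t(\sigma)|^2\lesssim\sigma^{-2}$ for $\sigma\ge12\lambda$.

The Dirichlet heat kernel is dominated by the free one [5]. Hence $1_{[0,\sigma]}(P)$ has norm $O(\sigma^{n/2})$ from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$. Summing over dyadic $\sigma$,
$$\|\,|m_t|^2(P)\chi\|_\infty\lesssim\|\chi\|_1+\sum_{\sigma\ge\lambda}\sigma^{n-2}(1+\sigma)^{-2n}\|(1-\Delta)^n\chi\|_1\lessapprox1.$$
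This bounds $W$, and also $\|\partial y^0\|_2^2=2\int W\,dx$. The same energy bound holds with $\chi$ replaced by $\Delta^d\chi$. The sup norms now follow from the $L^2\to L^\infty$ bound, since $n>2$, and from the equation. ∎

### The potential

Let $\tilde\zeta\in C_0^\infty((0,\infty))$ equal $1$ near $\sqrt{M+1}$. Define
$$\begin{aligned}G_T^{\rm in}={}&-\frac12\,\tilde\zeta\Big(\frac{J^{1/3}|\Psi|}{|e_0(x)|}\Big)\chi(x)\sum_jc_j|\Psi_j|^2\\&+\Xi(x,\Psi)\Big\{W(\tau,x)+f(\tau,x)\big(y\zeta(y)-y^0(\tau,x)\big)\Big\}.\end{aligned}$$
On its support, $x\in\operatorname{supp}\chi$ and $J^{-1/3}\lesssim|\Psi|\lessapprox J^{-1/3}$. By the two lemmas, $|\nabla_u^2G_T^{\rm in}|\lessapprox1/J$. Since $p<3$, this is at most $|u|^{p-1}$ on the support when $T$ is large. Integrating from $u=0$ gives (1.1).

For $0\le t\le2T$, the function $u^0=(\Gamma,y^0)$ solves $\square u^0=\nabla_uG_T^{\rm in}(x,u^0)$ exactly. Indeed, the cutoffs equal $1$ near $u^0$, and $\partial_yG_T^{\rm in}=f$ there. The expression in braces exerts no force on $\Psi$, because its $\tau$-derivative at $y=y^0$ is $\partial_tW-f\partial_ty^0=0$.

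Next let $p_1=\min(p,n/(n-2))$ and
$$\Phi(y)=(1-\zeta(T^\beta y))\,|y|^p(1+y^2)^{(p_1-p)/2}.$$
Take $0\le b\in C_0^\infty((1,5))$ with $b=1$ on $[3/2,4]$, and set
$$G_T^{\rm out}=b(|x|/T)\int_0^y\Phi.$$
Finally, let $G=\sum_T(G_T^{\rm in}+G_T^{\rm out})$, where $T$ runs through a sequence that increases so fast that the following conditions hold.

(a) The terms have disjoint supports in $x$, and those with $T'<T$ are supported in $|x|\le T/10$.

(b) For $T'<T$, the terms with index $T'$ vanish near the values of the function $u^0$ belonging to $T$. This is possible because these terms vanish near $u=0$, while $\sup|u^0|\to0$.

(c) For $T'>T$, the same is true of $G_{T'}^{\rm in}$.

To arrange (c), recall Rellich's identity $\int_{\partial B}|\partial_re_0|^2=2\omega_0^2$. Since $|\partial_re_0|$ is largest on $\mathcal C$, (4.1) gives
$$|\Gamma|\ge c_T\operatorname{dist}(x,\partial B)\quad\text{near }\mathcal C,\quad 0\le t\le2T.$$
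On the support of $G^{\rm in}_{T'}$ this distance is at least $(\log T')^{-C}$, whereas $|\Psi|$ is at most a negative power of $T'$.

The function $G$ is smooth on $\Omega\times\mathbb R^{2M+3}$ and satisfies (1.1) and (1.4). The data of $u^0$ tend to zero with all their derivatives as $T\to\infty$.

### Proof of Theorem 1.2

Suppose that the solution $u=(\Psi,y)$ with the data of $u^0$ exists up to time $6T$. It vanishes for $|x|>t+2$, so $G_T^{\rm out}$ does not act where $t+|x|<2T-2$. By (b), (c) and local uniqueness, $u=u^0$ in that cone. In view of (a),
$$\square y=f+H\quad\text{for }t-|x|\le\tfrac32T,\ |x|\le5T,\qquad H=b(|x|/T)\Phi(y)\ge0.\tag{4.2}$$

We first bound $y$ in the far region by the test function method ([17], [25]). Let $0\le\Theta\le1$ be a cutoff at scale $T$ which equals $1$ on
$$E=\{0\le t\le5T,\ 2T\le|x|\le3T\}$$
and is supported in $\{t<6T,\ 3T/2<|x|<4T\}$. Fix $L$ with $(L-2)(p_1-1)\ge2$. For $2T^{-\beta}\le\delta\le1$,
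$$|y|\Theta^{L-2}\le\delta+C\delta^{1-p}\Phi(y)\Theta^L.$$
Indeed, if the left side exceeds $\delta$, then $\delta^{1-p}\Phi(y)\gtrsim|y|(|y|/\delta)^{p_1-1}\ge|y|\Theta^{-2}$.

On the support of $\Theta$ we have $\square y=\Phi(y)$, so
$$\iint\Phi(y)\Theta^L\lesssim T^{-2}\iint|y|\Theta^{L-2}.$$
Taking $\delta$ to be a large multiple of $T^{-\beta}$ and absorbing, we obtain
$$\iint_E|y|\lesssim T^{n+1-\beta}.\tag{4.3}$$

We now show that the source radiates more than (4.3) permits. We use averages of plane waves as in [23], and a harmonic weight as in [26]. Let $\phi$ be harmonic in $\Omega$, zero on $\partial\Omega$, and tend to $1$ at infinity. Then $0<\phi<1$ and $\nabla^d(1-\phi)=O(\langle x\rangle^{2-n-d})$. By Hopf's lemma, $\int\chi\phi\gtrapprox1$.

Put $\tilde\phi=1-\zeta(\lambda|x|)(1-\phi)$. Let $\eta(x)\ge0$ be a cutoff at scale $T$, equal to $1$ for $|x|\le2T$ and to $0$ for $|x|\ge3T$. Given a smooth $g$ supported in $(-\infty,3T/2]$, with $|g|\le1$ and $|g'|\lesssim\lambda$, let
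$$h(t,x)=\frac1{|S^{n-1}|}\int_{S^{n-1}}g(t-x\cdot\omega)\,d\omega.$$
Then $\square h=0$. We test (4.2) against $\tilde\phi\eta h$.

The function $\square(\tilde\phi\eta h)$ is supported in the union of $E$ and $\{|x|\le2/\lambda\}$. In the latter set $y=y^0$, and
$$\big\||x|\,(h\Delta\tilde\phi+2\nabla\tilde\phi\cdot\nabla h)\big\|_{L^2_x}\lesssim\lambda^{1/2}.$$
Hardy's inequality, Lemma 4.2 and (4.3) therefore give
$$\Big|\iint f\phi h+\iint H\eta h\Big|\lessapprox\mu T\lambda^{1/2}+T^{n+1-\beta}\sup_E\big(T^{-2}|h|+T^{-1}|\nabla h|\big).\tag{4.4}$$

First let $g\ge0$ be a cutoff at scale $T$ which equals $1$ on $(-\infty,T]$. Then $h\ge0$, and $h\gtrsim1$ where $t-|x|\le T/2$ and $|x|\le3T$. Since $H\ge0$, (4.4) gives
$$\iint_{t-|x|\le T/2}H\eta\lessapprox T+T^{n-1-\beta}.\tag{4.5}$$

Next let $g(t)=m(t)g_1(t/T)$, where $0\le g_1\le1$ is a nonzero bump supported in $(1/4,1/2)$. Now $h$ is supported where $t-|x|\le T/2$. For $T\le|x|\le3T$ the phase in the integral defining $h$ has size $\lambda T$. Its only possible critical points on the support are $\omega=\pm x/|x|$, and they are nondegenerate. Thus
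$$|h|+\lambda^{-1}|\nabla h|\lesssim(\lambda T)^{-\nu},\qquad T\le|x|\le3T.$$
On $\operatorname{supp}\chi$, on the other hand, $h=g(t)+O(\lambda)$, so that $\iint f\phi h\gtrapprox\mu T$.

Insert these bounds and (4.5) into (4.4), and absorb the term $\mu T\lambda^{1/2}$. Using (1.5), we get
$$T^{-(2A+1)/M}=\mu\lessapprox(\lambda T)^{-\nu}\big(1+\lambda T^{n-1-\beta}\big)=T^{-(n-2)/2}+T^{\frac2{p_*-1}-\frac2{p-1}}.$$
Since $p<p_*$, both exponents on the right are negative, and they do not depend on $M$. If $M$ was chosen large enough, this is false for all large $T$. The corresponding solutions therefore blow up by time $6T$. ∎

### A related result

In three dimensions the same obstacle raises the blowup range of the model equation, if complex values are allowed.

**Proposition 4.3.** *Let $n=3$ and $1<p<3$, and let $K$ be the bowl. There are smooth compatible complex data, supported in $|x|\le2$ and arbitrarily small in $C^\infty$, for which the solution of $\square u=|u|^p$ blows up.*

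*Proof.* Take the data of $iT^{-\epsilon}\operatorname{Re}\psi_0$, where $0<p\epsilon<\beta-1$. Since $\operatorname{Im}u$ is a free wave, it equals $T^{-\epsilon}\operatorname{Re}\psi_0$.

Suppose that $u$ exists up to time $2T$. Test the equation for $\operatorname{Re}u$ against $\phi(x)\zeta(t/T)^L$, with $L$ large. Hölder's inequality and the finite speed of propagation give
$$\iint|u|^p\phi\,\zeta(t/T)^L\lesssim T^{2-\beta}.$$
By (4.1) the left side is $\gtrapprox T^{1-p\epsilon}$. This is impossible for large $T$. ∎

Standard facts on the energy method for semilinear wave equations, used above without comment, may be found in [4].
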